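\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ulambda}{\boldsymbol{\lambda}}

\begin{document}

\title{Arithmeticity of the image of the braid group in Hecke and Yokonuma--Hecke algebras at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
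\maketitle

\begin{abstract}
We study the image of the braid group in the simple modules of the Hecke algebra of type $A$ at a root of unity of order $e\neq1,2,3,4,6$. For partitions with fewer than $e/2$ rows, and so for all simple modules of the Temperley--Lieb algebra, we prove a dichotomy: either the module is one of the unitary representations of Jones and Wenzl, or the image is an arithmetic group. This extends a theorem of Venkataramana on the Burau representation. We deduce arithmeticity results for the Yokonuma--Hecke algebra and for the algebra of braids and ties.
\end{abstract}

\section{Introduction}

The Hecke algebra of type $A$ and the Yokonuma--Hecke algebra $Y_{d,n}$ owe their place in knot theory to the homomorphisms they receive from the braid group $B_n$. In \cite{JP}, Jacon and Poulain d'Andecy identified the subalgebra of $Y_{d,n}$ spanned by the braids, over a suitable base ring, with an algebra of fixed points. They related it to the algebra of braids and ties of \cite{AJ} and parametrized its simple modules, including at roots of unity. This describes the linear span of the braids, and it leaves open the finer question of the image of the group itself. At a root of unity this image preserves a lattice, so it lies in the group of integral points of its Zariski closure. It is \emph{arithmetic} if it has finite index there, and \emph{thin} otherwise \cite{Sa}.

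Closures of these images have been studied extensively: by Freedman, Larsen and Wang for the unitary representations of Jones and Wenzl \cite{FLW}, by Kuperberg for the Temperley--Lieb algebra \cite{Ku}, and by Marin for a generic parameter \cite{Ma}. Images over finite fields are treated in \cite{BMM}. Much less is known about arithmeticity. For the Burau representation, A'Campo proved it at $-1$ \cite{AC}, and Venkataramana proved it at a primitive $e$-th root of unity for $n>2e$ \cite{V2}. For small $n$ the Burau image can be thin \cite{DM,Mc}. Apart from finite images and low-dimensional examples, we know of no earlier arithmeticity theorem for a simple module of the Hecke algebra which is not an exterior power of the Burau module.

In this paper we prove such a theorem. Let $\zeta$ be a root of unity of order $e\neq1,2,3,4,6$, and let $D^\lambda$ be the simple module labelled by a partition $\lambda$ with $h<e/2$ rows. When $\lambda_1-\lambda_h+h\leq e$, this is a Jones--Wenzl representation. We show that \emph{in every other case the image of $B_n$ is arithmetic} (Theorem \ref{main}). Unless $\lambda$ is a hook, the image is commensurable with the whole group $\SU(D^\lambda)(\Z[\zeta])$. No condition on $n$ is needed, and the result covers the simple modules which occur in the tensor powers of the vector representation of quantum $\mathfrak{sl}_N$, for all $e>2N$ with $e\ne6$. We also treat non-semisimple modules (Theorem \ref{main2}), and modules for $Y_{d,n}$ and its subalgebras of fixed points (Theorem \ref{YH}).

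The proof is an induction on $n$. A power of the full twist on $e$ strands acts trivially on the Jones--Wenzl modules, and non-trivially on the others. Its normal closure in $B_{n-1}$ therefore sees only those composition factors on which arithmeticity is already known. Rigidity theorems then reduce the problem to a question about a Lie algebra, which we answer with the modular branching rules. The first step of the induction and the use of opposite unipotent radicals follow Venkataramana \cite{V2}; see also \cite{SV}. We do not decide whether the Jones--Wenzl representations themselves are arithmetic, and we do not treat general partitions with $e/2$ or more rows.

Section 2 collects what we need on Hecke algebras. Section 3 contains two tools for recognizing arithmetic groups. The main theorems are stated and proved in Section 4, and Section 5 applies them to Yokonuma--Hecke algebras.

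\section{Hecke algebras at roots of unity}

Throughout, $e\geq5$ and $e\neq6$, $\zeta$ is a primitive $e$-th root of unity, and $F=\Q(\zeta)$. The real subfield $F^+$ of $F$ is then different from $\Q$. All modules are finite-dimensional.

\subsection{Definitions}

Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard generators of $B_n$. The Hecke algebra $\cH_n$ is the quotient of $FB_n$ by the relations $(\sigma_j-\zeta)(\sigma_j+1)=0$. In every $\cH_n$-module, $B_n$ preserves a lattice. Let $z_m=(\sigma_1\cdots\sigma_{m-1})^m$ be the full twist on the first $m$ strands. The Jucys--Murphy elements $L_m=\zeta^{1-m}z_mz_{m-1}^{-1}$ commute, and their eigenvalues are powers of $\zeta$. Hence, for $n\geq e$, the braid
\[u:=z_e^{\,e}\]
acts unipotently on every $\cH_n$-module.

We write $S^\lambda$ for the Specht modules and $D^\lambda$, with $\lambda$ an $e$-regular partition of $n$, for the simple modules. They are absolutely simple, and $\sigma_j$ acts by $\zeta$ on $D^{(n)}$. A simple module is determined by the multiplicities of the joint eigenvalues of the $L_m$. It is therefore self-dual for the anti-automorphism fixing the $\sigma_j$, and it is isomorphic to its Hermitian dual. Thus $D^\lambda$ carries a non-degenerate $B_n$-invariant Hermitian form $\langle\ ,\ \rangle$, which we take linear in the first variable.

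\subsection{Branching rules}

The restriction to $\cH_{n-1}$ of a module $M$ is $\Res M=\bigoplus_{i\in\Z/e\Z}\Res_iM$, where $\Res_iM$ is the generalized $\zeta^i$-eigenspace of $L_n$. The node $(r,c)$ has content $c-r$, and is an $i$-node if $c-r\equiv i \pmod e$. A removable $i$-node $A$ of $\lambda$ is \emph{normal} if the addable $i$-nodes above $A$ can be matched injectively with removable $i$-nodes, each lying strictly between its partner and $A$. Let $\varepsilon_i(\lambda)$ be the number of normal $i$-nodes.

We use the following known facts. See \cite{Mat} for (B1), \cite{Br,Gr} for (B2)--(B5), and \cite{CMT} for (B6).
\begin{itemize}
\item[\textbf{(B1)}] The composition factors $D^\nu$ of $S^\lambda$ satisfy $\nu\trianglerighteq\lambda$, and $D^\lambda$ occurs once if $\lambda$ is $e$-regular. The module $\Res_iS^\lambda$ has the composition factors of $\bigoplus_AS^{\lambda-A}$, where $A$ runs over the removable $i$-nodes.
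\item[\textbf{(B2)}] If $A$ is normal and $\lambda-A$ is $e$-regular, then $D^{\lambda-A}$ is a composition factor of $\Res D^\lambda$.
\item[\textbf{(B3)}] The minimal polynomial of $L_n$ on $\Res_iD^\lambda$ is $(x-\zeta^i)^{\varepsilon_i(\lambda)}$. If $\varepsilon_i(\lambda)>0$ and $A$ is the lowest normal $i$-node, then the head and the socle of $\Res_iD^\lambda$ are both $D^{\lambda-A}$, and this composition factor has multiplicity $\varepsilon_i(\lambda)$.
\item[\textbf{(B4)}] If $j\neq i\pm1$, then $\Res_i\Res_jM\cong\Res_j\Res_iM$.
\item[\textbf{(B5)}] The twist $(D^\lambda)^\#$ of $D^\lambda$ by $\sigma_j\mapsto-\zeta\sigma_j^{-1}$ is labelled by the Mullineux conjugate of $\lambda$. If $\lambda$ has $h$ rows and its $e$-rim has $a$ nodes, this conjugate has $a-h$ or $a-h+1$ rows.
\item[\textbf{(B6)}] For $k<e/2$, the module $D^{(n-k,1^k)}$ is the twist of $\bigwedge^kD^{(n-1,1)}$ by a character of $B_n$ of finite order.
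\end{itemize}

\begin{lemma}\label{double}
Let $V=D^\lambda$ with $\varepsilon_i(\lambda)=2$. Let $N$ be the endomorphism of $V$ equal to $\zeta^{-i}L_n-1$ on $E=\Res_iV$ and to $0$ on the other summands of $\Res V$. Then $N$ is skew-adjoint, its image $I$ is totally isotropic, and $I$ is the socle of $E$.
\end{lemma}
\begin{proof}
Since $L_n$ is unitary, the summands $\Res_jV$ are orthogonal and $1+N$ is unitary. As $N^2=0$, the map $N$ is skew-adjoint and $I$ is totally isotropic. The module $I\ne0$ is both a submodule and a quotient of $E$, so its head and socle are the simple module in (B3). This module occurs twice in $E$. Since $I\subset E\cap\ker N$ and $E/(E\cap \ker N)\cong I$, it occurs only once in $I$. So $I$ is simple.
\end{proof}

\subsection{Narrow and wide partitions}

Let $\Lambda_n$ be the set of partitions of $n$ with fewer than $e/2$ rows. They are $e$-regular. By (B1), if $\lambda\in\Lambda_n$, then the composition factors of $\Res D^\lambda$ have labels in $\Lambda_{n-1}$.

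\begin{Def}
The \emph{width} of a partition $\lambda$ with $h$ rows is $w(\lambda):=\lambda_1-\lambda_h+h$. We call $\lambda$, and $D^\lambda$, \emph{narrow} if $w(\lambda)\leq e$, and \emph{wide} otherwise.
\end{Def}

The contents of the top and bottom removable nodes differ by $w(\lambda)-1$. Also $w(\lambda)\leq\lambda_1+h-1\leq n$. So a wide partition has $n\geq e+1$, and is a hook if $n=e+1$. The narrow modules are the Jones--Wenzl representations: their form is definite for $\zeta=\exp(2i\pi/e)$ \cite{We}.

\begin{lemma}\label{narrow}
Let $\lambda\in\Lambda_n$ have $h$ rows.
\begin{itemize}
\item[\textbf{(i)}] If $\lambda$ is narrow and $n\geq e$, then $u$ acts trivially on $D^\lambda$.
\item[\textbf{(ii)}] If $\lambda_1+h-1\geq e$, in particular if $\lambda$ is wide, then the label of $(D^\lambda)^\#$ is not in $\Lambda_n$.
\end{itemize}
\end{lemma}
\begin{proof}
A unipotent operator preserving a definite form is trivial, which gives (i). In (ii), the rim of $\lambda$ has at least $e$ nodes, hence so has its $e$-rim. By (B5), the conjugate has at least $e-h>e/2$ rows.
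\end{proof}

We shall use the following consequence of \cite[\S4]{FLW} once.
\begin{itemize}
\item[\textbf{(B7)}] Let $n\geq5$, and let $\mu\in\Lambda_n$ be narrow, not a hook, and such that $(D^\mu)^\#\not\cong D^\mu$. Then the Zariski closure of $B_n$ in $\GL(D^\mu\otimes_F\C)$ contains the special linear group.
\end{itemize}
This is proved there for $\zeta=\exp(2i\pi/e)$, and follows for the other embeddings of $F$ by Galois conjugation.

\section{Arithmetic groups}

We regard $F$-vector spaces as $\Q$-vector spaces, and unitary groups as algebraic groups over $\Q$. A subgroup $\Gamma\subset\GL(M)$ preserving a lattice is \emph{arithmetic} if it has finite index in the stabilizer of this lattice in its Zariski closure over $\Q$. In that case, if $X$ is a nilpotent element of the rational Lie algebra of the closure, some positive power of $\exp X$ lies in $\Gamma$.

We say that $\Gamma$ is \emph{arithmetic of higher rank} if, in addition, the identity component of its closure is semisimple and its $\Q$-simple factors, if there are any, are $\Q$-isotropic and of real rank at least $2$. If a Hermitian $F$-space $V$ has an isotropic vector, then $\SU(V)$ is such a factor, because $F^+\neq\Q$.

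\subsection{A gluing lemma}

Let $\Gamma$ be an arithmetic subgroup of a simply connected $\Q$-simple $\Q$-isotropic group $\mathbf S$ of real rank at least $2$. We use two theorems of Margulis \cite[Ch. IV, VIII]{Mar}.
\begin{itemize}
\item[\textbf{(A1)}] A normal subgroup of $\Gamma$ is central or has finite index.
\item[\textbf{(A2)}] A representation of $\Gamma$ on a finite-dimensional $\Q$-vector space agrees, on a subgroup of finite index, with a rational representation of $\mathbf S$.
\end{itemize}
Statement (A2) extends at once to products of such groups. We also use the facts that a Zariski dense subgroup of a unipotent $\Q$-group is arithmetic if it preserves a lattice, and that surjective $\Q$-morphisms send arithmetic subgroups to arithmetic subgroups. The next lemma is of a standard kind; compare \cite{V2}.

\begin{lemma}\label{glue}
Let $\Gamma\subset\GL(M)$ preserve a lattice and a filtration of $M$. If its image on each graded piece is arithmetic of higher rank, then $\Gamma$ is arithmetic.
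\end{lemma}
\begin{proof}
We may assume that the closure $\mathbf H$ of $\Gamma$ is connected. Let $\mathbf U$ be the kernel of its action on the graded pieces. Then $\mathbf H/\mathbf U$ is semisimple. Let $\mathbf S_1,\dots,\mathbf S_r$ be the $\Q$-simple factors of its adjoint group. Each comes from a graded piece, so the image $\Gamma_j$ of $\Gamma$ in $\mathbf S_j$ is arithmetic of higher rank.

We show by induction that the image $\Delta_j$ of $\Gamma$ in $\mathbf S_1\times\dots\times\mathbf S_j$ is arithmetic. The group $\Delta_j\cap\mathbf S_j$ is normal in $\Gamma_j$. If it were trivial, $\Delta_j$ would be the graph of a homomorphism $\Delta_{j-1}\to\Gamma_j$, and by (A2) it would not be Zariski dense in the product. So it has finite index by (A1), as required. Hence the image of $\Gamma$ in $\mathbf H/\mathbf U$ is arithmetic.

Let $\mathbf U_0$ be the closure of $\Gamma\cap\mathbf U$. It is normal in $\mathbf H$. The image of $\Gamma$ in $\mathbf H/\mathbf U_0$ is dense, and is isomorphic to its image in $\mathbf H/\mathbf U$. By (A2), $\mathbf H/\mathbf U_0$ is semisimple, so $\mathbf U_0=\mathbf U$. Thus $\Gamma\cap\mathbf U$ is arithmetic in $\mathbf U$, and the lemma follows.
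\end{proof}

\subsection{A criterion for unitary groups}

Let $V$ be a non-degenerate Hermitian $F$-space of dimension at least $3$, and let $\Gamma\subset\operatorname U(V)$ preserve a lattice. We say that $\Gamma$ is \emph{full} if it contains an arithmetic subgroup of $\SU(V)$. The determinants of the elements of $\Gamma$ are roots of unity, so a full group is commensurable with the integral points of $\SU(V)$.

For an isotropic vector $v\neq0$, let $U_v$ be the group of unitary maps which fix $v$ and act trivially on $v^\perp/Fv$. It is the unipotent radical of the stabilizer of $Fv$. We use the following theorem of Tits, Vaserstein, Raghunathan and Venkataramana, which needs $F^+\neq\Q$ (see \cite{Ra,V1}, and \cite{V2} for this formulation).
\begin{itemize}
\item[\textbf{(A3)}] If $\Gamma$ contains arithmetic subgroups of $U_v$ and $U_{v'}$, with $\langle v,v'\rangle\neq0$, then $\Gamma$ is full.
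\end{itemize}
An element $g\in U_v$ acts on $v^\perp$ by $w\mapsto w-\langle w,x_g\rangle v$ for a unique $x_g\in v^\perp/Fv$. The map $g\mapsto x_g$ is the abelianization of $U_v$. Let $\cX(v)$ be the $\Q$-span of the $x_g$ with $g\in\Gamma\cap U_v$. Conjugation shows that
\begin{equation}\label{stab}
\text{if $\gamma\in\Gamma$ and $\gamma v=cv$, then $\cX(v)$ is stable under $\bar c\,\gamma$.}
\end{equation}

\begin{lemma}\label{horo}
If $\Gamma$ is irreducible on $V$ and $\cX(v)=v^\perp/Fv$ for some $v$, then $\Gamma$ is full.
\end{lemma}
\begin{proof}
The group $\Gamma\cap U_v$ is Zariski dense in $U_v$, hence arithmetic. By irreducibility, $\langle\gamma v,v\rangle\neq0$ for some $\gamma\in\Gamma$. Apply (A3) with $v'=\gamma v$.
\end{proof}

For $x,y\in V$, define a skew-adjoint map by $X_{x,y}(w):=\langle w,y\rangle x-\langle w,x\rangle y$. If $I$ is totally isotropic, let $\mathfrak z(I)$ be the $\Q$-space of skew-adjoint maps with image in $I$. It contains $X_{x,y}$ for $x,y\in I$, and the product of any two of its elements is zero.

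\begin{Prop}\label{crit}
Let $\Gamma$ be the image of $B_n$ in a simple module $V$. Let $I\subset V$ be totally isotropic of dimension at least $4$, and let $(\ ,\ )$ be an auxiliary non-degenerate Hermitian form on $I$. Assume that, for all $x,y\in I$ with $(x,y)=0$, a positive power of $1+X_{x,y}$ lies in $\Gamma$. Then $\Gamma$ is full.
\end{Prop}
\begin{proof}
Fix an embedding $F\subset\C$. Let $G$ be the Zariski closure of $\Gamma$ in $\GL(V_\C)$, with $V_\C=V\otimes_F\C$, and let $\mathfrak g$ be its Lie algebra. We first show that $G\supset\SL(V_\C)$.

If $(x,y)=0$, then $\mathfrak g$ contains $X_{x,cy}$ for all $c\in F$. So it contains the nilpotent map $w\mapsto\langle w,y\rangle x$, of rank one if $x,y\ne0$. The space $V_\C$ is a semisimple $\mathfrak g$-module, and such a map is non-zero on exactly one simple summand. This summand has multiplicity one. Since $\Gamma$ permutes the isotypic components transitively, they are all simple. If $\sigma_j$ permuted $\ell>1$ of them cyclically, its spectrum would contain a coset of the group of $\ell$-th roots of unity. This is impossible, as the spectrum lies in $\{\zeta,-1\}$. So $\mathfrak g$ is irreducible, and it is semisimple because it is traceless. It is normalized by a transvection, so it is $\mathfrak{sl}(V_\C)$ or $\mathfrak{sp}(V_\C)$ \cite[Th. 1.4]{Ka}. It contains non-proportional maps of rank one with the same image, which excludes the second case.

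Now fix linearly independent $v,w\in I$ with $(w,v)=0$. The elements $1+X_{cw,v}\in U_v$ show that $Fw\subset\cX(v)$. Let $\gamma\in\Gamma$, transport $(\ ,\ )$ to $\gamma I$, and put $J=\gamma I\cap v^\perp$. We claim that
\begin{equation}\label{claim}
\text{if $J\not\subset w^\perp$, then the image of $J$ lies in $\cX(v)$.}
\end{equation}
Suppose $x,y\in J$ satisfy $(x,y)=0$ and $\langle w,y\rangle\neq0$. For $c\in F$, a positive power of $1+X_{x,cy}$ lies in $\Gamma$ and fixes $v$. By (\ref{stab}), $\cX(v)$ contains
\[X_{x,cy}(c'w)=c'\bigl(\bar c\,\langle w,y\rangle x-c\,\langle w,x\rangle y\bigr)\qquad\text{for all }c,c'\in F .\]
Taking $c=1$ and $c=\zeta$ gives $Fx\subset\cX(v)$. Given $x\in J$, such a $y$ exists unless $(\cdot,x)$ is a non-zero multiple of $\langle\cdot,w\rangle$ on $J$. The form $(\ ,\ )$ has rank at least $2$ on $J$, so the exceptional $x$ lie in a proper subspace of $J$. This proves (\ref{claim}).

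If $\cX(v)\neq v^\perp/Fv$, then there is $v'\notin Fv$ orthogonal to all the spaces $J$ in (\ref{claim}). Consider the conditions on $\gamma$ that $\langle\cdot,v\rangle$ and $\langle\cdot,w\rangle$ be independent on $\gamma I$, and that $\langle\cdot,v\rangle$ and $\langle\cdot,v'\rangle$ be independent on $\gamma I$. Each defines a non-empty Zariski open subset of $\SL(V_\C)$, so some $\gamma\in\Gamma$ satisfies both. Then $J\not\subset w^\perp$ and $J\not\subset v'^\perp$, a contradiction. We conclude by Lemma \ref{horo}.
\end{proof}

\section{The image of the braid group in the Hecke algebra}

\subsection{Main results}

\begin{Th}\label{main}
Let $\lambda$ be a wide partition of $n$ with fewer than $e/2$ rows. Then the image of $B_n$ in $\GL(D^\lambda)$ is arithmetic of higher rank. If $\lambda$ is not a hook, or if $\lambda=(n-1,1)$, it is commensurable with the group of integral points of $\SU(D^\lambda)$.
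\end{Th}

\begin{Th}\label{main2}
Let $n\geq e+1$, and let $M$ be an $\cH_n$-module whose composition factors have labels in $\Lambda_n$. Let $K$ be the group of braids acting trivially on the narrow composition factors of $M$. Then the image of $K$ in $\GL(M)$ is arithmetic.
\end{Th}

\begin{Rem}$\ $
\begin{itemize}
\item[\textbf{(i)}] A narrow module has a definite form. So, for $\lambda\in\Lambda_n$, Theorem \ref{main} says that the image is arithmetic as soon as the invariant form is isotropic over $F$.
\item[\textbf{(ii)}] For the Temperley--Lieb algebra, the theorem applies to all $\lambda=(\lambda_1,\lambda_2)$ with $\lambda_2>0$ and $\lambda_1-\lambda_2\geq e-1$. The number of remaining simple modules is bounded independently of $n$. For $e=5$, the first case beyond the Burau module is $\lambda=(6,2)$: the image of $B_8$ is commensurable with a unitary group in $20$ variables over $\Z[\zeta]$.
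\item[\textbf{(iii)}] Twisting by $\#$ gives the same results for the Mullineux conjugates of these partitions.
\end{itemize}
\end{Rem}

We prove Theorem \ref{main} by induction on $n$, together with two further assertions on a wide $\lambda\in\Lambda_n$:
\begin{itemize}
\item[\textbf{(a)}] $u$ acts non-trivially on $D^\lambda$;
\item[\textbf{(b)}] if $\lambda$ is not a hook, then $D^\lambda$ has a totally isotropic subspace of dimension $4$.
\end{itemize}

\subsection{Hooks}

The next proposition is Venkataramana's theorem \cite{V2} when $n>2e$. We need it for all $n\geq e+1$, and we prove it by his method of taking commutators with full twists.

\begin{Prop}\label{burau}
If $n\geq e+1$, the image of $B_n$ in $V=D^{(n-1,1)}$ is full, and $u$ acts non-trivially.
\end{Prop}
\begin{proof}
Put $t=\zeta^{-1}$. We multiply each $\sigma_j$ by $t$, which changes the image only up to finite index. Take a space with basis $\alpha_1,\dots,\alpha_{n-1}$ and Hermitian form
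\[\langle\alpha_j,\alpha_j\rangle=1,\qquad\langle\alpha_{j+1},\alpha_j\rangle=-(1+t)^{-1},\qquad\langle\alpha_j,\alpha_k\rangle=0\ \ \text{if $|j-k|>1$}.\]
Then $V$ is its quotient by the radical, with $\sigma_j(w)=w-(1+t)\langle w,\alpha_j\rangle\alpha_j$. Let $R_m$ be the span of $\alpha_1,\dots,\alpha_{m-1}$. It is non-degenerate if $e\nmid m$. The twist $z_m$ acts by $t^m$ on $R_m$ and trivially on $R_m^\perp$. In particular $R_{e+1}\cong D^{(e,1)}$ embeds in $V$. On it, $L_{e+1}$ is not semisimple by (B3), while $z_{e+1}$ is a scalar. So $u\neq1$.

The vector $v=\sum_{j=1}^{e-1}(1-t^j)\alpha_j$ is orthogonal to $\alpha_j$ for $j\neq e$, and not to $\alpha_e$. So it is isotropic, and $v^\perp/Fv$ is the orthogonal sum of the image $V_1$ of $R_e$ and the span $V_2$ of the $\alpha_j$ with $j>e$. These spaces are non-degenerate. They are irreducible under the $\sigma_j$ with $j<e$ and with $j>e$ respectively, except that $V_2=0$ if $n=e+1$.

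The twist $z_{e-1}$ fixes $v$, acts by $t^{-1}$ on $V_1$, and fixes the $\alpha_j$ with $j>e$. So the commutator $g=[z_{e-1},\sigma_{e-1}]$ lies in $U_v$, and $x_g\in V_1$. On $R_e$, the eigenspaces of $z_{e-1}$ are $R_{e-1}$ and $Fv$, and $\sigma_{e-1}$ does not preserve $R_{e-1}$. So $x_g\neq0$. By (\ref{stab}), the non-zero space $\cX(v)\cap V_1$ is stable under $t^{-1}$ and under $B_e$. Hence it is $V_1$.

Let now $n\geq e+2$. The orthogonal projection of $\alpha_{e+1}$ to $R_{e+1}$ is $cv$ with $c\neq0$. So $z_{e+1}$ acts by $t$ on $R_e$ and trivially on $V_2$. The commutator $g'=[z_{e+1},\sigma_{e+1}]$ lies in $U_v$, and $x_{g'}\in V_2$. On the plane spanned by $v$ and $\alpha_{e+1}$, the eigenvectors of $z_{e+1}$ are $v$ and $\alpha_{e+1}-cv$, while those of $\sigma_{e+1}$ are $v$ and $\alpha_{e+1}$. So $x_{g'}\neq0$. By (\ref{stab}), applied to $z_{e+1}$ and to the $\sigma_j$ with $j>e$, we get $V_2\subset\cX(v)$. We conclude by Lemma \ref{horo}.
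\end{proof}

By (B6), Theorem \ref{main} and (a) follow for all wide hooks in $\Lambda_n$. This includes the initial case $n=e+1$.

\subsection{The normal closure of the twist}

\begin{Prop}\label{levi}
Assume Theorem \ref{main} and \textbf{(a)} for $\Lambda_m$, with $m\geq e+1$. Let $M$ be an $\cH_m$-module whose composition factors have labels in $\Lambda_m$. Let $K$ be a normal subgroup of $B_m$ which contains $u$ and acts trivially on the narrow composition factors. Let $\mathcal W$ be the set of isomorphism classes of wide non-hook composition factors, together with $D^{(m-1,1)}$ if a wide hook occurs.
\begin{itemize}
\item[\textbf{(i)}] The image of $K$ in $\GL(M)$ is arithmetic.
\item[\textbf{(ii)}] The rational Lie algebra $\fh$ of its closure has a Levi subalgebra $\bigoplus_{W\in\mathcal W}\su(W)$. The summand $\su(W)$ acts in the standard way on the composition factors isomorphic to $W$, and by exterior powers on the wide hooks if $W=D^{(m-1,1)}$. It acts trivially on all other composition factors.
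\end{itemize}
\end{Prop}
\begin{proof}
For $W\in\mathcal W$, the image of $K$ in $\GL(W)$ is normal in a full group and contains a non-trivial unipotent element. By (A1), it is full. So (i) follows from (B6) and Lemma \ref{glue}.

The action on the composition factors maps $\fh$ to $\bigoplus_{\mathcal W}\su(W)$, with nilpotent kernel, and surjectively to each summand. We must show that this map is surjective. If it is not, Goursat's lemma gives an isomorphism $\su(W)\cong\su(W')$ with $W\neq W'$. It commutes with $B_m$, because $B_m$ normalizes $\fh$.

Write $W_\tau=W\otimes_{F,\tau}\C$ for an embedding $\tau$ of $F$. The dual of $W_\tau$ is $W_{\bar\tau}$. After complexifying, we find embeddings $\tau,\tau'$ such that $W_\tau$ is the twist of $W'_{\tau'}$ by a character $\sigma_j\mapsto c$. Comparing eigenvalues gives
\[\{\tau\zeta,-1\}=\{c\,\tau'\zeta,-c\}.\]
Either $c=1$ and $\tau'=\tau$, so that $W\cong W'$; or $c=-\tau\zeta$ and $\tau'=\bar\tau$, so that $W\cong(W')^\#$. The first case is excluded by assumption, and the second by Lemma \ref{narrow}(ii).
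\end{proof}

Theorem \ref{main2} will follow from Theorem \ref{main}, by Lemma \ref{narrow}(i) and Proposition \ref{levi}(i).

\subsection{End of the proof of Theorem \ref{main}}

Let $\lambda\in\Lambda_n$ be wide and not a hook, with $h$ rows, and put $V=D^\lambda$. Then $n\geq e+2$. By induction, Proposition \ref{levi} applies to $\Res V$, with $K$ the normal closure of $u$ in $B_{n-1}$. The resulting Lie algebra $\fh$ consists of skew-adjoint maps and is normalized by $B_{n-1}$.

We shall find a totally isotropic subspace $I\subset V$ of dimension at least $4$, and a non-degenerate Hermitian form $(\ ,\ )$ on it, such that
\begin{equation}\label{goal}
X_{x,y}\in\fh\qquad\text{for all $x,y\in I$ with $(x,y)=0$}.
\end{equation}
This gives (b). By Propositions \ref{levi}(i) and \ref{crit}, it also shows that the image of $B_n$ is full. In each case below, $\Res V$ has a wide composition factor, so (a) follows by induction.

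Let $A$ and $A'$ be the top and bottom removable nodes of $\lambda$. There are four cases.

\paragraph{Case 1: $w(\lambda)\geq e+2$, or $\lambda_1=\lambda_2$.} Put $\mu=\lambda-A$. If $\lambda_1>\lambda_2$, then $w(\mu)=w(\lambda)-1$ and $\mu_2=\lambda_2\geq2$. If $\lambda_1=\lambda_2$, then $A\neq A'$, since a rectangle in $\Lambda_n$ is narrow. Then $w(\mu)=w(\lambda)$ and $\mu_2\geq\lambda_1-1\geq2$. In both situations $\mu$ is wide and is not a hook.

The only addable node above $A$ is in the first row, and its content exceeds that of $A$ by at most $h<e$. So $A$ is normal. The other partitions obtained from $\lambda$ by removing a node strictly dominate $\mu$. By (B1) and (B2), $W=D^\mu$ has multiplicity one in $\Res V$.

Let $\fs\cong\su(W)$ be the corresponding summand of a Levi subalgebra of $\fh$. As an $\fs$-module, $V$ is the orthogonal sum of a copy $W_0$ of $W$ and a trivial module. The form on $W_0$ is proportional to that of $W$, and $\fs=\su(W_0)$. By (b) for $\mu$, the space $W_0$ contains a totally isotropic subspace $I$ of dimension $4$. Then $\mathfrak z(I)\subset\fs$, and (\ref{goal}) holds for any auxiliary form.

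\medskip
In the remaining cases, $w(\lambda)=e+1$ and $\lambda_1>\lambda_2$. The contents of $A$ and $A'$ then differ by $e$, so these nodes have the same residue $i$. They are the only removable $i$-nodes, and no addable $i$-node lies above $A'$. Thus $\varepsilon_i(\lambda)=2$.

\paragraph{Case 2: $\lambda_h=1$, and $\lambda$ is not of the form $(a,2,1^{h-2})$.} Let $C$ be the removable node in a row of length $\lambda_2$. Its content exceeds that of $A'$ by at least $2$, and is smaller than that of $A$. So no other removable node, and no addable node above $C$, has the residue of $C$. By (B1) and (B2), $D^{\lambda-C}$ has multiplicity one in $\Res V$. The partition $\lambda-C$ has width $e+1$ and is not a hook. We conclude as in Case 1.

\paragraph{Case 3: $\lambda_h\geq2$.} Let $E=\Res_iV$, and let $I$ be its socle, which is totally isotropic by Lemma \ref{double}. It is isomorphic to $W=D^{\lambda-A'}$, and $\lambda-A'$ has width $e+2$. This partition is a hook only if $\lambda=(e+1,2)$. Then $W$ is the Burau module, and $\Res V$ involves no other wide hook. So in all situations $W\in\mathcal W$, $\dim W\geq4$, and $\su(W)$ acts non-trivially on exactly two composition factors of $\Res V$, namely $I$ and $V/I^\perp$. By (B2), $E$ also has the composition factor $D^{\lambda-A}$. We show that $\mathfrak z(I)\subset\fh$.

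We have $\mathfrak u(V)\otimes_\Q\C=\bigoplus_\tau\mathfrak{gl}(V_\tau)$, where $\tau$ runs over the embeddings of $F$ up to conjugation. Fix $\tau$, and from now on write $V,E,I,I^\perp$ for the scalar extensions along $\tau$. It suffices to prove that $\fh\otimes\C$ contains the subspace $\operatorname{Hom}(V/I^\perp,I)$ of this summand $\mathfrak{gl}(V)$.

Let $\fs\cong\mathfrak{sl}(W_\tau)$ be the corresponding simple summand of a Levi subalgebra of $\fh\otimes\C$, and let $\fa$ be the ideal it generates. Both lie in $\mathfrak{gl}(V)$. Since Levi subalgebras are conjugate under inner automorphisms, $\fa$ is normalized by $B_{n-1}$. Decompose $V$ under $\fs$ as
\[V=I\oplus J\oplus V_0,\qquad J\cong I,\quad J\subset E,\quad I^\perp=I\oplus V_0,\]
with $V_0$ trivial. Note that $E\cap V_0\neq0$.

The projection $\fh_\tau$ of $\fh\otimes\C$ to $\mathfrak{gl}(V)$ preserves $I$ and $I^\perp$. Separating the standard and the dual isotypic components of $\fh_\tau$ under $\fs$, we get
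\[\fh_\tau=(I\otimes P)\oplus(Q\otimes J^*)\oplus\mathfrak d,\qquad P\subset V_0^*,\quad Q\subset V_0,\]
where $\mathfrak d$ preserves $I\oplus J$ and $V_0$. The first two summands lie in $\fa$. Taking brackets shows that $\mathfrak d$ preserves $P$ and $Q$. So the subspaces
\[V'=I\oplus J\oplus Q\qquad\text{and}\qquad V''=\{x\in V_0\mid\beta(x)=0\text{ for all }\beta\in P\}\]
are $\fh_\tau$-stable. The algebra $\fs$ acts trivially on $V/V'$ and on $V''$, hence so does $\fa$.

Now $\fa V$ is a $B_{n-1}$-submodule containing $J$. Since $E$ has simple head, $E\subset\fa V\subset V'$, and so $E\cap V_0\subset Q$. The vectors killed by $\fa$ form a $B_{n-1}$-submodule meeting $I$ trivially. Since $E$ has simple socle, $E\cap V''=0$. Hence there are $x\in Q$ and $\beta\in P$ with $\beta(x)\neq0$. For $v\in I$ and $\varphi\in J^*$, we then have
\[[\,v\otimes\beta,\ x\otimes\varphi\,]=\beta(x)\,v\otimes\varphi\in\fa .\]
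These maps span $\operatorname{Hom}(V/I^\perp,I)$. So $\mathfrak z(I)\subset\fh$, and (\ref{goal}) holds.

\paragraph{Case 4: $\lambda=(a,2,1^{k-1})$ with $k\geq2$.} Here $a+k=e+1$, $n=e+2$ and $i\equiv-k$, so $i\neq0,\pm1$. We have $\Res V=E\oplus E'$, with $E=\Res_iV$ and $E'=\Res_0V$. The node $(2,2)$ is normal, so $E'$ is the wide hook $D^{(a,1^k)}$. The socle $I$ of $E$ is totally isotropic, and is isomorphic to $D^\mu$ for the narrow partition $\mu=(a,2,1^{k-2})$. The nodes $(1,a)$ and $(2,2)$ of $\mu$ are normal, so
\[0\neq\Res_0I\neq I .\]
Moreover $\Res_0I=D^{(a,1^{k-1})}$, so $\dim I\geq e-2\geq4$ by (B6); here $e\geq7$, since $\lambda$ has at least three rows.

Let $X$ be the map equal to $\log u$ on $E$ and to $0$ on $E'$. We claim that $X\neq0$ and that its image lies in $\Res_0I$.
\begin{itemize}
\item The residues of $\mu$ are all the elements of $\Z/e\Z$, with $0$ taken twice. So, for $j\neq0$, the $\cH_e$-module $\Res_jE$ lies in the block of an $e$-core. This block is a simple algebra, so $X$ vanishes on $\Res_jE$.
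\item By (B4), $\Res_0E\cong\Res_iE'$. Both removable nodes of $(a,1^k)$ are normal $i$-nodes, and $z_{e+1}$ is a scalar on $E'$. By Lemma \ref{double}, $\log u$ therefore maps $\Res_iE'$ onto its simple socle. So $X$ maps $\Res_0E$ onto its simple socle, which lies in the non-zero submodule $\Res_0I$.
\end{itemize}
This proves the claim. In particular $X\in\mathfrak z(I)$.

It follows that $K$ acts on $E$ through the abelian group $1+\mathfrak z(I)$. The projection of $\fh$ to $\operatorname{End}(E)$ is thus abelian, while its projection to $\operatorname{End}(E')$ is semisimple. So $\fh$ is the direct sum of these projections, and it contains all the $B_{e+1}$-conjugates of $X$.

Let $N$ be as in Lemma \ref{double}, and put $\eta=\zeta-\zeta^{-1}$. The formula $(Nx,Ny):=\eta\langle Nx,y\rangle$ defines a non-degenerate $B_{e+1}$-invariant Hermitian form on $I$. The map $Y\mapsto YN$ is a $B_{e+1}$-equivariant isomorphism from the space $F^+\oplus\mathcal Y_0$ of self-adjoint endomorphisms of $I$ onto $\mathfrak z(I)$. Here $\mathcal Y_0$ is the traceless part.

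We have $\mathcal Y_0\otimes_\Q\C=\bigoplus_\tau\mathfrak{sl}(I_\tau)$, with $\tau$ as in Case 3. Since $\mu$ has $k$ rows and $a+k-1=e$, Lemma \ref{narrow}(ii) and (B7) show that these summands are irreducible $B_{e+1}$-modules. They are pairwise non-isomorphic, because $\sigma_1$ has the eigenvalues $1$ and $(-\tau\zeta)^{\pm1}$ on $\mathfrak{sl}(I_\tau)$. They are permuted transitively by the Galois group. So $\mathcal Y_0$ is an irreducible and non-trivial $\Q B_{e+1}$-module.

By the claim, $X=YN$ with $Y$ neither zero nor invertible. So $Y$ is not a scalar, and the $\Q$-span of its conjugates contains $\mathcal Y_0$. Thus $\mathcal Y_0N\subset\fh$. Finally, for $x,y\in I$, the map $X_{x,y}$ corresponds to the endomorphism
\[s\mapsto-\eta^{-1}\bigl((s,y)x-(s,x)y\bigr)\]
of $I$, which is traceless if $(x,y)=0$. This gives (\ref{goal}), and completes the proofs of Theorems \ref{main} and \ref{main2}. \qed

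\section{Yokonuma--Hecke algebras and the algebra of braids and ties}

We use the notation of \cite[\S3]{JP}, with the parameter $q$ specialized so that $q^2=\zeta$, and we work over a number field $F'$ containing $q$. Let $V^\lambda$ be $F'\otimes_FD^\lambda$, with the generator $T_k$ of the Hecke algebra acting as $q^{-1}\sigma_k$. The simple $Y_{d,n}$-modules are labelled by the $d$-tuples $\ulambda=(\lambda^1,\dots,\lambda^d)$ of $e$-regular partitions of total size $n$, and
\[V^{\ulambda}=\bigoplus_I\,(V^{\lambda^1}\otimes\dots\otimes V^{\lambda^d})\otimes w_I .\]
Here $I=(I_1,\dots,I_d)$ runs over the ordered partitions of $\{1,\dots,n\}$ with $|I_a|=|\lambda^a|$.

The braid $\sigma_j$ acts through the generator $g_j$. If $j$ and $j+1$ lie in different parts of $I$, it exchanges them in $I$. If both lie in $I_a$, it acts by $T_k$ on the $a$-th factor, where $j$ is the $k$-th element of $I_a$.

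For a subgroup $G\subset\mathfrak S_d$, the algebra of fixed points $Y_{d,n}^G$ contains the $g_j$. For $F'$ large enough, its simple modules are direct summands of the $V^{\ulambda}$ \cite[\S3.3]{JP}. For $G=\mathfrak S_d$ and $d\geq n$, it is the algebra of braids and ties.

\begin{Th}\label{YH}
Assume that each $\lambda^a$ either has at most one row, or is wide with fewer than $e/2$ rows. Then the image of $B_n$ in $\GL(V^{\ulambda})$ is arithmetic. So is its image in each simple $Y_{d,n}^G$-summand of $V^{\ulambda}$.
\end{Th}
\begin{proof}
It is enough to consider the pure braid group $P_n$. For $\beta\in P_n$ and $J\subset\{1,\dots,n\}$, let $\beta_J$ be the braid formed by the strands in $J$. By the formulas above, $\beta$ preserves the summand indexed by $I$, and acts on it by $\beta_{I_1}\otimes\dots\otimes\beta_{I_d}$.

The map $\beta\mapsto\beta_{I_a}$ sends $P_n$ onto $P_{|I_a|}$. By Theorem \ref{main}, the resulting representation of $P_n$ on $V^{\lambda^a}$ has an image which is arithmetic of higher rank, or finite if $\lambda^a$ has at most one row. By Lemma \ref{glue}, the direct sum of these representations, over all $I$ and $a$, has arithmetic image. The images in $V^{\ulambda}$ and in its summands are obtained from this one by morphisms of algebraic groups over $\Q$, so they are arithmetic.
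\end{proof}

\end{document}
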